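\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\br}{\mathbf r}
\newcommand{\bc}{\mathbf c}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ngl}{\mathrm{neg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Cutoff for the Diaconis--Gangolli random walk on dense binary contingency tables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
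The Diaconis--Gangolli walk, or switch chain, is the standard way to sample a bipartite graph with given degrees. We prove that it has cutoff from every starting graph, with a window of order at most $n^2$, for all tame dense degree sequences on $m+n$ vertices. The degrees need not be close to regular. The relaxation time is asymptotic to $mn/(4\gamma)$, where $\gamma$ is the least eigenvalue of an explicit operator built from the maximum entropy matrix. When no degree is isolated from the others, the worst-case cutoff occurs at $\frac{mn}{4\gamma}\log n$.
\end{abstract}

\section{Introduction}
Bipartite graphs with prescribed degrees are a basic null model in statistics and network science. Such a graph is a \emph{binary contingency table}: an $m\times n$ matrix of zeros and ones with given row sums $\br=(r_i)$ and column sums $\bc=(c_j)$. Let $\Omega$ be the set of these tables and $\pi$ its uniform measure. The walk described by Diaconis and Gangolli \cite{DG} samples from $\pi$ as follows. Choose two distinct rows and two distinct columns uniformly at random. If the resulting submatrix is one of
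$$\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad \begin{pmatrix}0&1\\1&0\end{pmatrix},$$
replace it by the other. Otherwise do nothing.

How many steps are needed? Nestoridi and Nguyen \cite{NN} answered this for a variant in which the sums are prescribed only modulo $q$. That variant never rejects a move and is a random walk on an abelian group. For $q=2$ it has cutoff at $\frac18n^2\log n$. Here we answer the question for the original walk in the dense regime, where there is no group structure and, in general, no symmetry.

\begin{definition}
Let $\cP$ be the set of matrices in $[0,1]^{m\times n}$ with margins $\br,\bc$. The margins are \emph{$\delta$-tame} if $\delta\le m/n\le1/\delta$ and some matrix in $\cP$ has all its entries in $[\delta,1-\delta]$. A sequence of margins has \emph{no isolated degrees} if, for every fixed $\eta>0$,
$$\min_i\#\{k:|r_k-r_i|\le\eta n\}=n^{1-o(1)},\qquad \min_j\#\{l:|c_l-c_j|\le\eta n\}=n^{1-o(1)}.$$
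\end{definition}
The second condition holds, for example, when the rescaled degrees converge uniformly to continuous profiles, or when there are finitely many degrees, each shared by a positive fraction of the vertices.

Let $K$ be the transition matrix and $t_{rel}$ the inverse of its spectral gap. Put
$$d_x(k)=\|K^k(x,\cdot)-\pi\|_{T.V.},\qquad t^x_{mix}(\ep)=\min\{k:d_x(k)\le\ep\},\qquad t_{mix}(\ep)=\max_{x\in\Omega}t^x_{mix}(\ep).$$
The \emph{maximum entropy matrix} $P=(p_{ij})$ maximizes $S(Z)=-\sum[z_{ij}\log z_{ij}+(1-z_{ij})\log(1-z_{ij})]$ over $\cP$. Write $V_{ij}=p_{ij}(1-p_{ij})$, let $\cT$ be the space of real matrices with zero margins, and set
\begin{equation}\label{gamma}
\gamma=\min_{0\ne y\in\cT}\frac{\displaystyle\sum_{i<k,\ j<l}\sqrt{V_{ij}V_{il}V_{kj}V_{kl}}\Big(\frac{y_{ij}}{V_{ij}}-\frac{y_{il}}{V_{il}}-\frac{y_{kj}}{V_{kj}}+\frac{y_{kl}}{V_{kl}}\Big)^2}{\displaystyle mn\sum_{i,j}y_{ij}^2/V_{ij}}.
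\end{equation}
For $\delta$-tame margins, $\gamma$ lies between two positive constants depending only on $\delta$.

\begin{theorem}\label{main}
Fix $\delta>0$ and $\ep\in(0,1)$. Along any sequence of $\delta$-tame margins with $n\to\infty$, the Diaconis--Gangolli walk satisfies the following.
\begin{itemize}
\item[(a)] (Upper bound) $t_{mix}(\ep)\le(1+o(1))\frac{mn}{4\gamma}\log n$.
\item[(b)] (Lower bound) If there are no isolated degrees, then $t_{mix}(\ep)\ge(1-o(1))\frac{mn}{4\gamma}\log n$. In all cases, $\min_xt^x_{mix}(\ep)\ge c(\delta)\,n^2\log n$ for large $n$, where $c(\delta)>0$.
\item[(c)] (Window) $t^x_{mix}(\ep)-t^x_{mix}(1-\ep)\le C(\delta,\ep)\,n^2$ for every $x\in\Omega$.
\item[(d)] (Relaxation time) $t_{rel}=(1+o(1))\frac{mn}{4\gamma}$.
\end{itemize}
\end{theorem}

By (b) and (c), all tame margins give \emph{cutoff}, both from each starting table and in the worst case. Without isolated degrees, the worst-case cutoff time is asymptotic to $t_{rel}\log n$. We do not locate it exactly when there are isolated degrees.

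If all row sums are equal, then $p_{ij}=c_j/m$ and $\gamma=\frac1n\sum_j\frac{c_j}m(1-\frac{c_j}m)$. In particular, $\frac n2$-regular graphs on $n+n$ vertices need $n^2\log n$ steps. For an example that is irregular on both sides, let $m=n$ and $0\le a<\frac14$. Give half the vertices on each side degree $(\frac12+a)n$, and the rest degree $(\frac12-a)n$. Diagonalizing \eqref{gamma} by symmetry gives the eigenvalues $\frac14-ja^2$ for $j=1,2,3$, so the cutoff is at $n^2\log n/(1-12a^2)$.

\subsection{Literature}
Kannan, Tetali and Vempala \cite{KTV} conjectured that the walk mixes in polynomial time for all margins. After many partial results (see \cite{EGM}), Fu, Qin and Wang \cite{FQW} proved this through the bound $t_{rel}\le\binom m2\binom n2$. In our setting their bound gives $t_{mix}=O(n^6)$. The analogue for simple graphs is announced in \cite{OAI}.

Sharper bounds are known for sparse graphs. Tikhomirov and Youssef \cite{TY1,TY2} obtained the order $n\log n$ for regular bipartite graphs of fixed degree, with a step that proposes two existing edges. Robertson \cite{Rob} obtained $O(n\log n)$ for simple graphs with arbitrary bounded degrees. Cutoff was proved for the walk modulo $q$ in \cite{NN} and by Fang and Heeszel \cite{FH}, and for the edge counts between vertex types in a constrained switch chain in \cite{Mac}. We know of no published cutoff theorem for the walk on $\Omega$ with dense margins.

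Tameness is the usual hypothesis for dense graphs with given degrees \cite{BH,CDS}. Our approach follows the curvature method of Bakry and \'Emery \cite{BE}, which Salez \cite{Sal} connected to cutoff. Chafa\"i and Fathi \cite{CF} showed that a diffusion whose curvature equals its spectral gap has cutoff at an explicit time. Proposition \ref{grad} below is our substitute for that equality. The principle that a Poincar\'e inequality for the law at each time bounds the window is due to Pedrotti and Salez \cite{PS}.

\subsection{The walk has to forget which switches it made}
The constant $\gamma$ is the rate at which the mean table returns to $P$. We want gradients of arbitrary functions to decay at the same rate. A gradient on $\Omega$ has about $n^4$ components, one for each switch, while the table has only about $n^2$ coordinates. A function could assign unrelated values to different switches, and the motion of the mean says nothing about such a function.

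We rule this out on average under the law of the walk. Rearranging the recent switches gives a Harnack inequality for that law. The Harnack inequality implies that the increments of any function are nearly linear in the changed entries, with an error controlled by its second differences. The linear part then evolves by the Jacobian of the mean flow, which contracts at rate nearly $\gamma$ in a suitable norm.

\section{The contingency table walk and its mean flow}
Throughout, $n$ is large and $N=mn$. Positive constants $c,C$ may depend on $\delta$ and on parameters already fixed. For matrices, $|\cdot|$ is the Frobenius norm, $\|\cdot\|$ the operator norm, and $\odot$ the entrywise product. A \emph{line} is a row or a column. We order the lines so that $\br$ and $\bc$ are monotone.

A \emph{rectangle} $s$ is the set of four cells in two rows and two columns. Let $\sigma_s$ be its checkerboard matrix of $\pm1$'s, with either choice of sign. If $\Pi$ is the orthogonal projection onto $\cT$, then
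\begin{equation}\label{frame}
\frac1N\sum_s\sigma_s\ip{\sigma_s}{y}=\Pi y,\qquad\text{and hence}\qquad\Big|\frac1N\sum_sa_s\sigma_s\Big|^2\le\frac1N\sum_sa_s^2.
\end{equation}
Let $\tau_s$ be the involution that switches $s$ when possible. Put $\Delta_s(X)=\tau_sX-X\in\{0,\pm\sigma_s\}$ and $\nabla_sf=f\circ\tau_s-f$. Write $s\sim u$ if the two rectangles share a cell, and $s\perp u$ otherwise. Each $s$ has at most $4N$ neighbours $u\sim s$, and $\tau_s,\tau_u$ commute when $s\perp u$.

We work in continuous time. Each rectangle has a Poisson clock of rate $1/N$, and $\tau_s$ is applied when the clock of $s$ rings. One unit of time corresponds to $(m-1)(n-1)/4$ steps. Define
$$\cL f=\frac1N\sum_s\nabla_sf,\qquad H_t=e^{t\cL},\qquad\Gamma(f)=\frac1N\sum_s(\nabla_sf)^2,\qquad\Theta(f)=\frac1{N^2}\sum_{s\perp u}(\nabla_s\nabla_uf)^2.$$
The process $X_t$ starts at an arbitrary $x\in\Omega$. Its law is $\mu_t$, with density $h_t=\mu_t/\pi$. A quantity is \emph{negligible}, written $\ngl$, if it is $O(n^{-k})$ for every $k$, uniformly in $x$, $t$ and any other varying data. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

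Let $\nu_Z$ be the law of independent Bernoulli entries with mean matrix $Z$. We use the following results of Barvinok \cite[Lemma 1.3 and Theorems 1.1, 1.5, 2.1]{Bar}, which hold for any margins such that some $Z\in\cP$ has all entries in $(0,1)$. First, $p_{ij}/(1-p_{ij})=e^{a_i+b_j}$ for some reals $a_i,b_j$, so $\pi=\nu_P(\cdot\mid\Omega)$. Second, for every such $Z$ and an absolute constant $C$,
\begin{equation}\label{barv}
S(Z)-C(m+n)\log N\le\log|\Omega|\le S(P),\qquad \nu_Z(\Omega)\ge N^{-C(m+n)}.
\end{equation}
The last bound is his Theorem 2.1 with weights $z_{ij}/(1-z_{ij})$. For these weights, the infimum in that theorem is attained at the all-ones vectors. Hoeffding's inequality and a net on the sphere also give
\begin{equation}\label{net}
\nu_Z(\|X-Z\|>a)\le e^{Cn-ca^2}.
\end{equation}

\begin{lemma}\label{tame}
We have $c\le p_{ij}\le1-c$ and $|p_{ij}-p_{kl}|\le C(|r_i-r_k|+|c_j-c_l|)/n$.
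\end{lemma}
\begin{proof}
Take $Z\in\cP$ with entries in $[\delta,1-\delta]$. The numbers $(p_{ij}-z_{ij})(a_i+b_j)$ sum to zero, and each is at least $\delta|a_i+b_j|-1$. So in some row the average of $|a_i+b_j|$ is at most $1/\delta$. Normalize $a_i=0$ in that row. Then all but $\delta n/2$ columns have $|b_j|\le2/\delta^2$. Since every $r_i/n$ lies in $[\delta,1-\delta]$, all the $a_i$ are bounded. The column sums then bound all the $b_j$. Finally, $r_i$ is a function of $a_i$ with derivative of order $n$, and the same holds for columns.
\end{proof}

For $Z\in\cP$, let $F(Z)\in\cT$ be the $\nu_Z$-mean of $N^{-1}\sum_s\Delta_s$. On $\Omega$ this is the drift of the walk. Explicitly,
\begin{align}
F(Z)_{ij}&=\frac1N\sum_{k,l}\big[(1-z_{ij})(1-z_{kl})z_{il}z_{kj}-z_{ij}z_{kl}(1-z_{il})(1-z_{kj})\big]\label{F1}\\
&=\frac1N\big(r_ic_j-(ZZ^TZ)_{ij}\big)-\lambda_{ij}(Z)z_{ij},\label{F2}
\end{align}
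where $\lambda_{ij}(Z)=N^{-1}\big(\sum_kr_k+r_ic_j-(Z\bc)_i-(Z^T\br)_j\big)$. On $\cP$ we have $0\le\lambda_{ij}\le1$, because $\lambda_{ij}$ is the average over $k,l$ of $(1-z_{kl})z_{il}z_{kj}+z_{kl}(1-z_{il})(1-z_{kj})$. Extend $F$ to all matrices by \eqref{F2}. Then $F(Z+y)=F(Z)+J(Z)y+R(Z,y)$, where
\begin{align}
J(Z)y&=-\lambda(Z)\odot y+\tfrac1N\big[\diag(y\bc)Z+Z\diag(y^T\br)-yZ^TZ-Zy^TZ-ZZ^Ty\big],\label{J}\\
R(Z,y)&=\tfrac1N\big[\diag(y\bc)y+y\diag(y^T\br)-yy^TZ-yZ^Ty-Zy^Ty-yy^Ty\big].\label{R}
\end{align}
For $Z\in\cP$, the operator $J(Z)$ is bounded and preserves $\cT$. For $X\in\Omega$, the matrix $R(X,\Delta_s)$ has norm $O(1/n)$ and is supported on the four lines of $s$. Hence, for every matrix $\phi$,
\begin{equation}\label{Rs}
\frac1N\sum_s\ip{\phi}{R(X,\Delta_s)}^2\le\frac Cn|\phi|^2.
\end{equation}

Put $\ip yz_*=\sum y_{ij}z_{ij}/V_{ij}$. Under $\nu_P$, the two checkerboard patterns on $s$ both have probability $\omega_s=\prod_{e\in s}\sqrt{V_e}$. The derivative of the logarithm of their ratio in the direction $y$ is $\pm\ip{\sigma_s}y_*$. Therefore $F(P)=0$, and $J(P)=-A$ on $\cT$, where
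$$Ay=\frac1N\sum_s\omega_s\sigma_s\ip{\sigma_s}y_*.$$
The operator $A$ is self-adjoint for $\ip\cdot\cdot_*$, and $\gamma$ is its least eigenvalue on $\cT$. By \eqref{frame}, $\ip y{Ay}_*$ is comparable to $|\Pi(y/V)|^2$. Since $|y|_*^2=\ip y{\Pi(y/V)}$ for $y\in\cT$, we get $c\le\gamma\le C$.

Finally, we view $X\in\Omega$ as an orientation of the complete bipartite graph on the lines: $i\to j$ if $X_{ij}=1$, and $j\to i$ otherwise. Reversing an Eulerian subgraph $D$ gives a table $X^D\in\Omega$. We write $\Delta_D=X^D-X$ and $\nabla_Df=f(X^D)-f(X)$. Switches reverse directed $4$-cycles. A directed $2k$-cycle can be reversed by $k-1$ switches that form a quadrangulation of it: cut along a chord, reverse the directed half, and then reverse the other half. In particular, any two tables are joined by at most $N$ switches.

\subsection{Reaching regular tables}
\begin{lemma}\label{dens}
For every $\ep>0$ there is $t_0$ such that $h_t\le e^{\ep N}$ on $\Omega$ for all $t\ge t_0$.
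\end{lemma}
\begin{proof}
We first show that very small sets expand. Let $X$ be uniform on a set $B$ with $\pi(B)\le e^{-\ep N}$, and let $\beta=\PP(\tau_sX\notin B)$ for a uniform rectangle $s$. Fix a large $k$. Split the rows, and separately the columns, at random into groups of size $k$, ignoring the remainders. This gives disjoint $k\times k$ blocks. By the chain rule for entropy, $\log|B|$ is at least the sum over blocks of the entropy of the block given all entries outside it.

The \emph{fibre} of a block is the set of tables that agree with $X$ outside it. A fibre is connected by switches inside the block, so it is contained in $B$ except with probability $2^{k^2}k^4\beta$. Every line of $X-P$ sums to zero. By Hoeffding's inequality for sampling, all line sums of $X-P$ within the block are therefore at most $k^{2/3}$ in absolute value, with probability $1-o_k(1)$. In that case we can change the entries of $P$ on the block by at most $3k^{-1/3}$ so as to match the block margins of $X$. By \eqref{barv}, the logarithm of the size of the fibre is then at least $S(P|_{\rm block})-o_k(1)k^2$. Summing over blocks,
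$$S(P)-\ep N\ge\log|B|\ge S(P)-N\big(o_k(1)+2^{k^2}k^4\beta+O(k/n)\big).$$
Thus $\beta\ge c(\ep)$. Cheeger's argument now gives $\pi(\Gamma(\psi))\ge cN\pi(\psi^2)$ for every $\psi\ge0$ whose support has measure at most $e^{-\ep N}$.

As in the spectral profile method \cite{GMT}, apply this to $\psi_t=(h_t-e^{\ep N})_+$. We obtain $\frac d{dt}\pi(\psi_t^2)\le-\pi(\Gamma(\psi_t))\le-cN\pi(\psi_t^2)$. Since $|\Omega|\le2^N$, this yields $\max\psi_t^2\le4^Ne^{-cNt}$, which is at most $1$ after a bounded time. As $\ep$ was arbitrary, the lemma follows.
\end{proof}

Lemma \ref{dens} is too weak to control a single line, so we study lines separately. We treat rows; columns are the same. Put $q_{jl}=N^{-1}\sum_k(1-p_{kj})p_{kl}$, which is of order $1/n$, and
$$\Psi(z)_j=\sum_l\big[(1-z_j)z_lq_{lj}-z_j(1-z_l)q_{jl}\big],\qquad z\in[0,1]^n.$$
Writing $Z_i$ for row $i$ of $Z\in\cP$, formula \eqref{F1} gives
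\begin{equation}\label{row1}
\|F(Z)_i-\Psi(Z_i)\|_1\le C\|Z-P\|,\qquad\Psi(P_i)=0.
\end{equation}
The Jacobian of $\Psi$ has zero column sums and off-diagonal entries at least $c/n$. Such a matrix generates a contraction at rate $c$ in $\ell^1$ on vectors of sum zero. Hence, if $z(t)\in[0,1]^n$ has sum $r_i$ and $z'=\Psi(z)+e$, then
\begin{equation}\label{row2}
\tfrac d{dt}\|z-P_i\|_1\le-c\|z-P_i\|_1+\|e\|_1.
\end{equation}

\begin{definition}
A table $X$ is \emph{$\eta$-regular} if $\|X-P\|\le\eta n$ and the sum of $X-P$ over every interval of every line is at most $\eta n$ in absolute value.
\end{definition}

\begin{lemma}\label{reg}
For every $\eta>0$ there is $t_0$ such that, for $t\ge t_0$, the table $X_t$ is $\eta$-regular w.o.p.\ and every line of $\E X_t-P$ has $\ell^1$ norm at most $\eta n$.
\end{lemma}
\begin{proof}
By Lemma \ref{dens}, \eqref{barv} and \eqref{net}, for any $\eta'>0$ we have $\PP(\|X_t-P\|>\eta'n)\le e^{-cN}$ after a bounded time. Starting at any such time, follow row $i$ for a further time $T$ and call it $y(t)$, $0\le t\le T$. Let $z'=\Psi(z)$ with $z(0)=y(0)$. By \eqref{row2}, we can fix $T$ so that $\|z(T)-P_i\|_1\le\eta n/4$.

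Let $p=\log^2n$ and $E(t)=n^{-1}\sup_w\|\ip w{y(t)-z(t)}\|_{L^p}$, where $w$ ranges over deterministic vectors in $[-1,1]^n$. On vectors of sum $r_i$ we have $\Psi(z)=\Lambda z+z\ip\bc z/N$, where $\Lambda$ is deterministic and $\Lambda^T$ is bounded on $\ell^\infty$. So $\|\ip w{\Psi(y)-\Psi(z)}\|_{L^p}\le CnE(t)$. The martingale part of $\ip wy$ has bounded jumps at total rate $O(n)$, so its $L^p$ norm is $O(p\sqrt n)$. Together with \eqref{row1}, this gives
$$E(t)\le C\int_0^tE+CT\eta'+o(1).$$
For small $\eta'$, Gronwall's lemma gives $E(T)\le\eta/8$. By Markov's inequality, $|\ip w{y(T)-P_i}|\le\eta n/2$ except with probability $2^{-p}$. Take $w$ to be the indicator of an interval, or the sign vector of $\E y(T)-P_i$.
\end{proof}

A \emph{pattern} is a fixed finite oriented bipartite graph. A \emph{copy} of it in $X$ is an injection that preserves sides and arcs.

\begin{lemma}\label{ext}
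Let the pattern $G'$ be obtained from $G$ by adding $k$ vertices and some arcs incident with them. Suppose that each new vertex is adjacent to at most one vertex of $G$. If $\|X-P\|\le\eta_0n$ with $\eta_0$ small enough, then every copy of $G$ in $X$ extends to at least $cn^k$ copies of $G'$.
\end{lemma}
\begin{proof}
The constraint coming from $G$ leaves at least $\delta^2n$ choices for each new vertex. Count maps into these sets, replacing $X$ by $P$ on one arc between new vertices at a time. Each replacement changes the count by $O(\eta_0n^k)$. By Lemma \ref{tame}, the final count is at least $cn^k$. Only $O(n^{k-1})$ of the maps fail to be injective.
\end{proof}
We use only finitely many patterns. Fix $\eta_0$ that works for all of them, and let $\Omega_0=\{X\in\Omega:\|X-P\|\le\eta_0n\}$.

\subsection{A Harnack inequality}
\begin{proposition}\label{harn}
There is $t_0$ such that, for all $t\ge t_0$, all rectangles $s$ and all $\psi\ge0$,
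$$\mu_t(\psi\circ\tau_s)\le(\log n)^9\mu_t(\psi)+\ngl\cdot\|\psi\|_\infty.$$
\end{proposition}
\begin{proof}
We first show that reversing a typical $12$-cycle lowers $\mu_t$ by at most a constant factor. We then trade the given switch for such a cycle.

\textbf{Step 1: Typical cycles.} Call a directed $12$-cycle $D$ of $Z\in\Omega$ \emph{bad at time $t$} if $\mu_t(Z^D)<\kappa\mu_t(Z)$. We claim that for every $\eta>0$ there are $\kappa>0$ and $t_0$ such that, for $t\ge t_0$, w.o.p.\ $X_t$ has at most $\eta n^{12}$ bad cycles. Let $B$ be the set of tables that have more.

For each pair $(Z,D)$, fix five switches that lead from $Z^D$ to $Z$ through a quadrangulation of $D$. They cover $16$ cells. Say that $D$ \emph{occurs} if the rings in $[t-1,t]$ that touch these cells are exactly these five, in this order. Let $W$ count the bad cycles of $X_t$ that occur. Deleting the five rings changes the endpoint from $Z$ to $Z^D$, so
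$$\PP(X_t=Z,\ D\text{ occurs})\le N^{-5}\mu_t(Z^D),\qquad\text{and hence}\qquad\E[W\mid X_t]\le C\kappa N.$$

Keep the same bad cycles, but suppose for a moment that $X_{t-1}$ has law $\pi$. Each $\tau_u$ is a bijection, so $X_t$ is then independent of the rings. Given $X_t\in B$, the mean of $W$ is at least $\eta n^{12}N^{-5}e^{-16}/5!\ge2aN$, where $a>0$ does not depend on $\kappa$. The rings of an occurring cycle form a whole component under $\sim$, and they determine the cycle. Thus one ring changes $W$ by $O(1)$. The number of rings is Poisson with mean at most $N$. Conditioning on this number and using the bounded differences inequality, we get $\PP(X_t\in B,\ W\le aN)\le e^{-cN}$.

By Lemma \ref{dens}, for large $t_0$ the same event has probability at most $e^{-cN/2}$ for the actual walk. If $\kappa$ is small, then $\PP(W\le aN\mid X_t)\ge\frac12$. So $\mu_t(B)\le2e^{-cN/2}$, which proves the claim.

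\textbf{Step 2: Clearing the end of the history.} Fix $s$ and put $\beta=1/(8\log^2n)$. Let $\mathcal N$ be the event that no ring in $[t-\beta,t]$ touches a cell of $s$. Split the rings in $[t-\frac18,t]$ into components under $\sim$. By comparison with a Poisson branching process of mean $\frac12$, the components that touch $s$ contain at most $\log^2n$ rings w.o.p. Condition on $X_{t-1/8}$, on the components, and on the order of the rings within each. This determines $X_t$, while the set of times in each component is still a uniform sample. Since $(1-8\beta)^{\log^2n}\ge\frac13$,
\begin{equation}\label{clear}
\mu_t(B')\le3\,\PP(X_t\in B',\ \mathcal N)+\ngl\qquad\text{for every }B'\subset\Omega.
\end{equation}

\textbf{Step 3: Exchanging four rings.} Let $Z=X_{t-\beta}$, and suppose that $s$ is a directed cycle $v_1\to v_2\to v_3\to v_4\to v_1$ in $Z$. A \emph{frame} consists of twelve further distinct vertices $a_k,b_k,z_k$, with $k\in\mathbb Z/4\mathbb Z$, such that $Z$ has the arcs
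$$v_k\to b_k\to z_k\to a_k\to v_k,\qquad a_k\to b_{k+1}.$$
Together with $s$, a frame has $24$ cells. It contains the directed $12$-cycle $D=b_1z_1a_1b_2\cdots a_4$. Let $u_k$ be the rectangle $v_kb_kz_ka_k$, and $u_k'$ the rectangle $v_kv_{k+1}b_{k+1}a_k$. The $u_k$ are disjoint directed cycles in $Z$, and the $u_k'$ are disjoint directed cycles in $Z^D$. Checking each cell gives
\begin{equation}\label{trade}
\tau_{u_1'}\tau_{u_2'}\tau_{u_3'}\tau_{u_4'}Z^D=\tau_s\tau_{u_1}\tau_{u_2}\tau_{u_3}\tau_{u_4}Z.
\end{equation}
Call the frame \emph{usable} if $D$ is not bad at time $t-\beta$ and the rings in $[t-\beta,t]$ that touch its $24$ cells are exactly $u_1,\dots,u_4$, once each. Let $W'$ count the usable frames.

Given a usable frame, replace $Z$ by $Z^D$ and each ring $u_k$ by $u_k'$. The weight of the history is multiplied by at least $\kappa$. By \eqref{trade}, the endpoint changes from $Y$ to $\tau_sY$. In the new history, $u_k'$ is the only ring that touches the $k$th cell of $s$. So the new history determines the frame and the old history, up to the choice of $z_1,\dots,z_4$. Therefore
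\begin{equation}\label{count}
\E[W';\,X_t=Y]\le C\kappa^{-1}n^4\mu_t(\tau_sY).
\end{equation}

\textbf{Step 4: Many frames are usable.} By Lemmas \ref{reg} and \ref{ext}, and Step 1 with $\eta$ small, w.o.p.\ $Z$ has the following property: if $s$ is directed, then at least $cn^{12}$ frames have a cycle that is not bad. Condition on such a $Z$ with $s$ directed, and on $\mathcal N$.

Let $\mathcal U_k$ be the set of rectangles that contain $v_k$ and no other vertex of $s$. It has size of order $n^3$. In the window $[t-\beta,t]$, reveal the number of rings in each $\mathcal U_k$ and all rings outside these sets. W.o.p.\ the four numbers have order $\beta n$, and each line meets $O(\beta n)$ revealed rings. These rings touch only $O(\beta n^{12})$ frames. Each remaining frame whose cycle is not bad is usable with conditional probability at least $c(\beta n/n^3)^4(1-C/n)^{C\beta n}$. So the conditional mean of $W'$ is at least $c(\beta n)^4$.

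Every cell of a frame outside $s$ has some $a_k$ or $b_k$ as an endpoint. In a usable frame that vertex determines $u_k$, because only one ring touches the cell joining it to $v_k$. Hence a given cell outside $s$ lies in $O((\beta n)^3)$ usable frames, and changing one unrevealed ring changes $W'$ by $O((\beta n)^3)$. By bounded differences, $W'\ge c(\beta n)^4$ except with probability $e^{-c\beta n}$.

Now take $B'=\{Y:\mu_t(\tau_sY)<(\log n)^{-9}\mu_t(Y)\}$. On $\{X_t\in B'\}\cap\mathcal N$, the rectangle $s$ is directed in $Z$. By \eqref{clear} and \eqref{count},
$$\mu_t(B')\le C\beta^{-4}(\log n)^{-9}\mu_t(B')+\ngl.$$
So $\mu_t(B')$ is negligible, and the proposition follows.
\end{proof}

\subsection{Increments are nearly linear}
Define an operator on $\cT$ by $B(X)y=N^{-1}\sum_s\Delta_s\ip{\Delta_s}y$. By \eqref{frame}, $B(X)\le1$.

\begin{lemma}\label{ell}
For $X\in\Omega_0$ we have $B(X)\ge c$.
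\end{lemma}
\begin{proof}
Fix a large oriented complete bipartite graph $G_0$ with the following property: for any four vertices on one side, every pattern of orientations towards them is realized by a vertex on the other side. A random orientation will do. Attach $G_0$ to an arbitrarily oriented rectangle $s$ by \emph{spokes} with distinct ends in $G_0$. Choose the spokes so that each vertex of $s$ has an incoming and an outgoing one, and each arc of $s$ forms a directed $4$-cycle with two spokes and an arc of $G_0$.

We claim that $\sigma_s$ is a linear combination of the matrices $\Delta_u$, with $u$ a directed $4$-cycle of this pattern. By duality, it suffices to show that any arc weighting $\phi$ with sum zero on all such cycles is a gradient, that is, $\phi(v\to w)=\alpha(v)-\alpha(w)$.

For distinct rows $i,k$ of $G_0$, the weight $a(i,k)$ of a path $i\to j\to k$ in $G_0$ does not depend on $j$, and $a(k,i)=-a(i,k)$. Using a column $j$ with $i,i'\to j\to k,k'$, we see that $a(i,k)-a(i',k)$ does not depend on $k$. It therefore equals $\alpha(i)-\alpha(i')$ for some $\alpha$. The function $a(i,k)-\alpha(i)+\alpha(k)$ is antisymmetric and independent of $i$, so it vanishes. Hence $\phi$ is a gradient on $G_0$, and we may assume that it is zero there. An incoming and an outgoing spoke at a vertex of $s$ lie on a directed $4$-cycle through $G_0$, so they have opposite weights. After subtracting another gradient, $\phi$ vanishes on the spokes, and then also on $s$. This proves the claim.

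Apply Cauchy--Schwarz to this linear combination, average over the extensions given by Lemma \ref{ext}, and sum over $s$. The result is $\sum_s\ip{\sigma_s}y^2\le C\sum_u\ip{\Delta_u}y^2$. Now use \eqref{frame}.
\end{proof}

For $f:\Omega\to\mathbb R$ and $X\in\Omega_0$, let $g=g_f(X)\in\cT$ minimize $\sum_s(\nabla_sf-\ip g{\Delta_s})^2$. Set $g_f=0$ outside $\Omega_0$. The map $f\mapsto g_f$ is linear, and $|g_f|^2\le C\Gamma(f)$. Define the residuals $\rho_s=\nabla_sf-\ip g{\Delta_s}$ and $\rho_D=\nabla_Df-\ip g{\Delta_D}$. The normal equations are
\begin{equation}\label{normal}
\sum_s\Delta_s\rho_s=0\qquad\text{on }\Omega_0.
\end{equation}

In the next two lemmas, $t$ exceeds a large constant, expectations are taken under $\mu_t$, and $\cE=\E[\Gamma(f)+\Theta(f)]$. We write $a\prec b$ for $a\le(\log n)^Cb+\ngl\cdot\|f\|_\infty^2$. W.o.p.\ all tables within two switches of $X_t$ lie in $\Omega_0$. Since every quantity we estimate is at most $n^C\|f\|_\infty^2$, we may ignore the complementary event.

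\begin{lemma}\label{lin}
For $k\in\{4,6\}$ we have $\E\,n^{-k}\sum_D\rho_D^2\prec n^{-3}\cE$, where $D$ runs over the directed $k$-cycles of $X$.
\end{lemma}
\begin{proof}
For a function $\psi$ of $X$ and of a copy of a pattern $G$, put $\|\psi\|_G^2=\E\,1_{\Omega_0}n^{-|G|}\sum_{\rm copies}\psi^2$, where $|G|$ is the number of vertices.

\textbf{Step 1: Additivity.} We claim that, for arc-disjoint Eulerian subgraphs $D,D'$ of $G$,
\begin{equation}\label{add}
\|\nabla_Df\|_G^2\prec n^{-2}\cE,\qquad\|\nabla_{D\cup D'}f-\nabla_Df-\nabla_{D'}f\|_G^2\prec n^{-3}\cE.
\end{equation}
Split $D$ and $D'$ into directed cycles. To each cycle $v_1\to\dots\to v_L\to v_1$ attach its own new vertices $v_1',\dots,v_L'$. Add the arcs $v_1'\to v_1$, $v_j\to v_j'$ for $j>1$, and $v_{j+1}'\to v_j'$ for all $j$ modulo $L$. Also orient the chords of a quadrangulation of the new cycle. We can switch the rectangles $v_jv_{j+1}v_{j+1}'v_j'$ in the order $j=1,\dots,L$. This reverses the old and the new cycle and restores the arcs between them. We then restore the new cycle using its chords. By Lemma \ref{ext}, it suffices to prove \eqref{add} for the enlarged pattern.

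The reversals of $D$ and $D'$ are now fixed lists of switches $(s_a)$ and $(u_b)$. We always have $s_a\perp u_b$. The old vertices of a listed rectangle, if there are any, are the ends of one arc. Hence $s_a$ and $u_b$ together span at least seven vertices. By telescoping, the second expression in \eqref{add} is a bounded sum of terms $\nabla_{s_a}\nabla_{u_b}f$, each evaluated after the earlier switches of both lists.

Square, and extend the sum from copies to all side-preserving injections. The rectangles are now deterministic, so Proposition \ref{harn} removes the earlier switches. What remains is at most a constant times $n^{-7}\sum_{s\perp u}\E(\nabla_s\nabla_uf)^2\le Cn^{-3}\cE$. The same argument bounds the first expression by $n^{-4}\sum_s\E(\nabla_sf)^2\le Cn^{-2}\cE$.

\textbf{Step 2: A linear approximation.} We use a random cone, as in proofs of coboundary expansion \cite{Gro}. Fix $X\in\Omega_0$ and choose a uniform row $o$. For each vertex $v\ne o$, independently choose uniform directed paths $\mathsf p_v$ from $o$ to $v$ and $\mathsf q_v$ from $v$ to $o$. They have length $4$ if $v$ is a row and length $3$ if $v$ is a column. By Lemma \ref{ext}, their internal vertices have bounded joint density with respect to the uniform law.

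For a closed walk $W$, let $\phi(W)=\nabla_Wf$ if $W$ is a cycle. Let $\phi(W)=0$ if $W$ repeats a vertex or is undefined. For an arc $e=(v\to w)$, average over the random choices to define
$$\tilde\phi(e)=\mathbf E\big[\phi(\mathsf p_ve\mathsf q_w)-\phi(\mathsf p_v\mathsf q_v)\big].$$
Let $D$ be a directed $k$-cycle. Except with probability $O(1/n)$, the root, the internal vertices of the paths to and from $D$, and the vertices of $D$ are all distinct. They then form a copy of a fixed pattern, which has two decompositions into arc-disjoint cycles:
$$D\cup\bigcup_{v\in D}\mathsf p_v\mathsf q_v=\bigcup_{e=(v\to w)\in D}\mathsf p_ve\mathsf q_w.$$
Apply the second bound in \eqref{add} repeatedly to both decompositions. On the exceptional event, use Cauchy--Schwarz, which gains a factor $O(1/n)$, and then the first bound in \eqref{add}. This gives
$$\Big\|\nabla_Df-\sum_{e\in D}\tilde\phi(e)\Big\|_D^2\prec n^{-3}\cE.$$
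The sum equals $\ip{\tilde g}{\Delta_D}$ for some $\tilde g(X)\in\cT$ that does not depend on $D$ or $k$. Since $g$ is the least squares fit, the case $k=4$ follows. Lemma \ref{ell} then gives $\E\,1_{\Omega_0}|g-\tilde g|^2\prec\cE/n$. The case $k=6$ follows because $n^{-6}\sum_D\ip y{\Delta_D}^2\le Cn^{-2}|y|^2$ for every $y$.
\end{proof}

\begin{lemma}\label{comm}
Let $J(X)^*$ be the Frobenius adjoint of $J(X)$ on $\cT$. Then
$$\E\,|g_{\cL f}-\cL g_f-J(X)^*g_f|^2\prec\cE/n.$$
\end{lemma}
\begin{proof}
Call a family of functions $\chi_{s,u}$, indexed by the pairs $s\sim u$, \emph{small} if $N^{-2}\sum_{s\sim u}\E\chi_{s,u}^2\prec\cE/n$. By Lemma \ref{lin}, the families $\rho_s$ and $\rho_u$ are small. By Proposition \ref{harn}, composing with $\tau_s$ or $\tau_u$ preserves smallness.

The family $\ip{\nabla_ug}{\Delta_s\circ\tau_u}$ is small as well. It vanishes unless the switch $u$ and then the switch $s$ both succeed. In that case $\tau_s\tau_uX=X^D$, where $D$ is empty or is a directed $4$-cycle or $6$-cycle, and
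$$\ip{\nabla_ug(X)}{\Delta_s(\tau_uX)}=\rho_D(X)-\rho_u(X)-\rho_s(\tau_uX).$$
Each $6$-cycle arises from $O(1)$ pairs and each $4$-cycle from $O(n)$ pairs, so Lemma \ref{lin} applies. Composing with $\tau_u$ shows that $\ip{\nabla_ug}{\Delta_s}$ is small too.

By the definition of $g_{\cL f}$,
\begin{equation}\label{Bg}
B(X)(g_{\cL f}-\cL g)=\frac1{N^2}\sum_{s,u}\Delta_s\big(\nabla_s\nabla_uf-\ip{\nabla_ug}{\Delta_s}\big).
\end{equation}
If $s\perp u$, then $\nabla_u\Delta_s=0$, and the summand equals $\nabla_u(\Delta_s\rho_s)$. By \eqref{normal} at $X$ and at $\tau_uX$,
$$\sum_{s:\,s\perp u}\nabla_u(\Delta_s\rho_s)=-\sum_{s:\,s\sim u}\nabla_u(\Delta_s\rho_s).$$
If $s\sim u$, we expand instead
$$\nabla_s\nabla_uf=\ip g{\nabla_s\Delta_u}+\ip{\nabla_sg}{\Delta_u\circ\tau_s}+\nabla_s\rho_u.$$
Since $N^{-1}\sum_{u\sim s}\nabla_s\Delta_u=\nabla_sF$, the right side of \eqref{Bg} equals
$$\frac1N\sum_s\Delta_s\ip g{\nabla_sF}+\frac1{N^2}\sum_{s\sim u}\sigma_s\chi_{s,u}$$
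for a small family $\chi$. By \eqref{frame} and Cauchy--Schwarz, the second term has squared norm at most $4N^{-2}\sum\chi_{s,u}^2$. In the first term, $\nabla_sF=J(X)\Delta_s+R(X,\Delta_s)$. By \eqref{frame} and \eqref{Rs}, that term is $B(X)J(X)^*g+O(|g|/\sqrt n)$. Lemma \ref{ell} lets us cancel $B(X)$.
\end{proof}

\subsection{The gradient bound}
The operator $J(X)$ need not be close to $-A$, even when $X$ is regular. However, their difference is nearly triangular, and a change of norm makes it harmless.

\begin{lemma}\label{metric}
For every $\ep>0$ there are $\eta>0$ and a symmetric operator $M$ on $\cT$, with $c\le M\le C$, such that for all $\eta$-regular $X$ and all $g\in\cT$,
$$\ip{Mg}{J(X)^*g}\le-(\gamma-\ep)\ip{Mg}g.$$
\end{lemma}
\begin{proof}
In this proof, the constants in $O(\cdot)$ depend only on $\delta$. Write $\bar X=X-P$. Summation by parts gives $\lambda(X)=\lambda(P)+O(\eta)$ entrywise. By \eqref{J}, as operators on $\cT$,
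$$J(X)=-A+U+O(\eta),\qquad Uy=\tfrac1N\big[\diag(y\bc)\bar X+\bar X\diag(y^T\br)\big].$$

Split the rows into at most $k$ intervals, on each of which $r_i/n$ varies by at most $1/k$. Let $\Pi_1$ be the projection that averages over each interval of size at least $n/k^3$ and vanishes on the other intervals. Define $\Pi_2$ in the same way for columns. Put $Qy=(I-\Pi_1)y(I-\Pi_2)$ and $Q'=I-Q$.

The short intervals contain at most $n/k^2$ lines on each side. Using Lemma \ref{tame}, we get
$$|(I-\Pi_1)\mathbf 1|=O(n^{1/2}/k),\qquad|(I-\Pi_1)\br|=O(n^{3/2}/k),\qquad|(I-\Pi_1)P|=O(n/k),$$
and likewise for columns. By \eqref{J}, it follows that
$$(I-\Pi)Q=O(1/k),\qquad UQ=O(1/k),\qquad AQy=\lambda(P)\odot Qy+O(|y|/k).$$
The projection $Q$ commutes with entrywise multiplication by a matrix that is constant on products of intervals. Both $\lambda(P)$ and $V$ are entrywise within $O(1/k)$ of such matrices. Hence $Q'AQ=O(1/k)$, and $Q$ is self-adjoint for $\ip\cdot\cdot_*$ up to $O(1/k)$. Taking adjoints gives $AQ-QA=O(1/k)$.

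Next, let $a=y\bc/N$, so that $|a|=O(|y|/\sqrt n)$. By regularity,
$$|\Pi_1\diag(a)\bar X|\le|a|(k^3/n)^{1/2}\eta n,\qquad|\diag(a)\bar X\Pi_2|^2\le|a|^2\,k\,(\eta n)^2k^3/n.$$
The other term of $U$ is treated in the same way, so $Q'U=O(k^2\eta)$.

For $L\ge1$, define $(y,z)=\ip{Qy}{Qz}_*+L\ip{Q'y}{Q'z}_*$. If $y\in\cT$, then $Qy$ and $Q'y$ are within $O(|y|/k)$ of $\cT$. Therefore
$$(y,J(X)y)\le-\gamma(y,y)+O(|Qy|\,|Q'y|)+O(L/k+Lk^2\eta)|y|^2.$$
The middle term is $O(L^{-1/2})(y,y)$. Choosing $L$, then $k$, and then $\eta$, we obtain $(y,J(X)y)\le-(\gamma-\ep)(y,y)$. Finally, write $(y,z)=\ip y{M^{-1}z}$ on $\cT$ and take $y=Mg$.
\end{proof}

\begin{proposition}\label{grad}
For every $\ep>0$ there is $C$ such that, for all $f$ and all $T\ge0$, at every point of $\Omega$,
\begin{equation}\label{gr}
\Gamma(H_Tf)\le Ce^{-2(\gamma-\ep)T}H_T\Gamma(f)+\ngl\cdot\|f\|_\infty^2.
\end{equation}
Moreover, $\Gamma(H_Tf)\le e^{16T}H_T\Gamma(f)$.
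\end{proposition}
\begin{proof}
We have
$$\cL\Gamma(f)-\frac2N\sum_s\nabla_sf\,\nabla_s\cL f=\frac1{N^2}\sum_{s,u}\big[\nabla_u\big((\nabla_sf)^2\big)-2\nabla_sf\,\nabla_s\nabla_uf\big].$$
The pairs $s\perp u$ contribute $\Theta(f)$. For the pairs $s\sim u$, exchange $s$ and $u$ in the term $((\nabla_sf)\circ\tau_u)^2$. The summand becomes
$$\big((\nabla_uf)\circ\tau_s-\nabla_sf\big)^2-2(\nabla_sf)^2+2\nabla_sf\,\nabla_uf\ge-3(\nabla_sf)^2-(\nabla_uf)^2.$$
Let $\|f\|_\infty\le1$, and put $f_t=H_{T-t}f$, $\bar\Gamma(t)=\mu_t(\Gamma(f_t))$ and $\bar\Theta(t)=\mu_t(\Theta(f_t))$. We have shown that
\begin{equation}\label{cd}
\bar\Gamma'\ge\bar\Theta-16\bar\Gamma,
\end{equation}
which proves the second assertion.

Assume that $\ep<\gamma/4$. Let $g_t=g_{f_t}$ and $E(t)=\mu_t\ip{Mg_t}{g_t}$. By convexity, $\cL\ip{Mg}g\ge2\ip{Mg}{\cL g}$. Lemmas \ref{reg}, \ref{comm} and \ref{metric}, with Cauchy--Schwarz, give for $t\ge t_0$
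$$E'\ge2\mu_t\ip{Mg_t}{\cL g_t-g_{\cL f_t}}\ge2(\gamma-\ep)E-n^{-1/3}(\bar\Gamma+\bar\Theta)-\ngl.$$
Lemmas \ref{ell} and \ref{lin} give $cE\le\bar\Gamma\le CE+n^{-1/3}\bar\Theta+\ngl$. Add $\kappa$ times \eqref{cd} to the last display, where $\kappa>0$ is a small constant. The term $\kappa\bar\Theta$ absorbs all the errors involving $\bar\Theta$, and we obtain
$$(E+\kappa\bar\Gamma)'\ge2(\gamma-2\ep)(E+\kappa\bar\Gamma)-\ngl.$$
Integrate this over $[t_0,T]$, and use \eqref{cd} on $[0,\min(t_0,T)]$. Since $E+\kappa\bar\Gamma$ is comparable to $\bar\Gamma$, this proves \eqref{gr} with $2\ep$ in place of $\ep$.
\end{proof}

Let $\tilde d_x(t)=\|\mu_t-\pi\|_{T.V.}$ denote the distance in continuous time.

\begin{corollary}\label{cor}
The spectral gap of $\cL$ is at least $\gamma-o(1)$, and $\tilde d_x(\log^2n)$ is negligible. For $t\le\log^2n$ and all $f$,
\begin{equation}\label{lp}
\Var_{\mu_t}f\le C\mu_t(\Gamma(f))+\ngl\cdot\|f\|_\infty^2.
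\end{equation}
\end{corollary}
\begin{proof}
Since $\Omega$ has diameter at most $N$, we have $(\max f-\min f)^2\le N^3\|\Gamma(f)\|_\infty$. Apply \eqref{gr} with $T=\log n$ to a nonconstant eigenfunction with eigenvalue $-\lambda$, and divide by $\|\Gamma(f)\|_\infty$. This gives $n^{-2\lambda}\le Cn^{-2(\gamma-\ep)}+\ngl$, which proves the first claim. Taking $T=\log^2n$ shows that $H_Tf$ has negligible oscillation whenever $|f|\le1$, which proves the second. For \eqref{lp}, insert \eqref{gr} into the identity
\begin{equation}\label{var}
\Var_{\mu_t}f=\int_0^tH_a\Gamma(H_{t-a}f)(x)\,da.
\end{equation}
\end{proof}

\section{Proof of Theorem \ref{main}}
It suffices to prove (a)--(c) in continuous time. This reduction is standard \cite{CSC}, and we recall the argument. Let $k\to\infty$ with $k=O(n^2\log n)$, and let $t=4k/((m-1)(n-1))$. Concentration of the number of rings gives $\tilde d_x(t+1)\le d_x(k)+o(1)$.

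For the converse, at most a fraction $\frac n{2(n-1)}\le\frac23$ of the rectangles of a table can be switched. So $K=\frac13I+\frac23K'$ for a stochastic matrix $K'$. Put $k'=k+\lceil k^{2/3}\rceil$. By Wiener's theorem, the translates of a Gaussian span a dense subspace of $L^1(\mathbb R)$. By the local limit theorem, the law $\mathrm{Bin}(k',\frac23)$ is therefore within $\ep$ in $\ell^1$ of a linear combination of right translates of $\mathrm{Poi}(2k/3)$, with coefficients of total size $C(\ep)$. Hence $d_x(k')\le C(\ep)\tilde d_x(t)+\ep$. Both comparisons shift time by $O(n^2)$ steps.

\subsection{Proof of the lower bound}
By \eqref{frame}, a linear statistic $f=\ip\phi X$ has $\Gamma(f)\le|\phi|^2$. Corollary \ref{cor} therefore gives
\begin{equation}\label{linvar}
\Var\ip\phi X\le C|\phi|^2\qquad\text{under $\pi$, and under $\mu_t$ for $t\le\log^2n$.}
\end{equation}
So it is enough to follow the mean $Z_t=\E X_t$.

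\begin{lemma}\label{mean}
For $t\le\log^2n$ we have $|Z_t'-F(Z_t)|\le C$.
\end{lemma}
\begin{proof}
Let $Y=X_t-Z_t$. The difference to be bounded is $\E R(Z_t,Y)$. We pair each term of \eqref{R} with a deterministic matrix $\phi$ of norm $1$. By \eqref{linvar},
$$|\E\ip\phi{\diag(Y\bc)Y}|\le\sum_i\E|\ip{Y_i}\bc\ip{Y_i}{\phi_i}|\le C|\bc|\sqrt m\le Cn^2,$$
and the second term is similar. For deterministic $W$, \eqref{linvar} also gives $\E|YW^T|^2+\E|Y^TW|^2\le Cn|W|^2$. The next three terms are $\ip{Y^T\phi}{Y^TZ_t}$, $\ip{\phi Y^T}{YZ_t^T}$ and $\ip{\phi Y^T}{Z_tY^T}$, so each has mean $O(n^2)$.

The last term is $\ip{\phi Y^T}{YY^T}$. We have $\|\E YY^T\|\le Cn$ by \eqref{linvar}. An entry of $YY^T$ changes by $O(1)$ under a switch, and only $O(n^3)$ switches affect it. By \eqref{lp}, its variance is $O(n)$. Thus $\E|YY^T|^2\le Cn^3$, and the last term has mean $O(n^2)$ as well.
\end{proof}

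For a matrix $y$, let $\ell(y)$ be $1/n$ times the largest $\ell^1$ norm of a line.

\begin{lemma}\label{stab}
Suppose that $P+y_t\in\cP$ and $|y_t'-F(P+y_t)|\le C$ on $[0,T]$, where $T\le\log^2n$. If $\ell(y_0)+|y_0|/n\le\theta$ and $\theta$ is below a small constant, then for $0\le t\le T$,
$$|y_T-e^{-(T-t)A}y_t|\le Cne^{-\gamma T}\big(\theta^2e^{-c_0t}+n^{-1/3}\big)+C,$$
where $c_0>0$ depends only on $\delta$.
\end{lemma}
\begin{proof}
Write $\ell=\ell(y_t)$. Schur's test gives $\|y_t\|\le\ell n$, so $|R(P,y_t)|\le C\ell|y_t|$. Together with \eqref{row1} and \eqref{row2}, this gives, almost everywhere,
$$\tfrac d{dt}|y_t|_*\le-(\gamma-C\ell)|y_t|_*+C,\qquad\ell'\le-c\ell+C|y_t|/n+Cn^{-1/2}.$$
As long as $C\ell\le\gamma/2$, the first inequality gives $|y_t|\le C\theta ne^{-\gamma t/2}+C$. The second then gives $\ell\le C\theta e^{-c_0t}+Cn^{-1/2}$. For small $\theta$, the condition on $\ell$ therefore persists, and $\int_0^T\ell\le C$. The first inequality now improves to $|y_t|\le C\theta ne^{-\gamma t}+C$. Hence
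$$|y_t'+Ay_t|\le C\theta^2ne^{-(\gamma+c_0)t}+C\sqrt n\,e^{-\gamma t}+C,$$
and Duhamel's formula finishes the proof.
\end{proof}

From now on, let $y_t=Z_t-P$. Since $|y_t|^2\le C\ell(y_t)n^2$, Lemma \ref{reg} lets us apply Lemma \ref{stab} from a bounded time $t_0$ onwards. For every start $x$ we get
\begin{equation}\label{late}
|y_T-e^{-(T-t)A}y_t|\le Cne^{-\gamma T}\big(e^{-c_0t}+n^{-1/3}\big)+C,\qquad t_0\le t\le T\le\log^2n.
\end{equation}
Taking $t=t_0$ and $T=\log^2n$, and using Corollary \ref{cor}, we find that
\begin{equation}\label{pimean}
|\E_\pi X-P|\le C.
\end{equation}
By \eqref{linvar}, \eqref{pimean} and Chebyshev's inequality, $\tilde d_x(T)\to1$ whenever $|y_T|\to\infty$.

Every start has $|y_0|\ge cn$, and Lemma \ref{mean} gives $|y_t'|\le C|y_t|+C$. So $|y_T|\to\infty$ for $T=c\log n$. This proves the second assertion of (b). For the first assertion we need a slow direction that is spread over many cells.

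\begin{lemma}\label{spread}
If there are no isolated degrees, then for every fixed $\ep>0$ there is $\zeta\in\cT$ with
$$\|\zeta\|_\infty\le1,\qquad|\zeta|\ge n^{1-o(1)},\qquad\ip\zeta{A\zeta}_*\le(\gamma+\ep)|\zeta|_*^2.$$
\end{lemma}
\begin{proof}
Take a maximal set of row sums at mutual distances greater than $2\eta n$, and assign each row to a nearest one. The resulting classes have size $n^{1-o(1)}$, and row sums within a class differ by at most $4\eta n$. Do the same for columns.

Let $q(y)=(\gamma+\ep)|y|_*^2-\ip y{Ay}_*$. Take $z\in\cT$ with $Az=\gamma z$ and $|z|=1$, so that $q(z)\ge\ep$. By Lemma \ref{tame} and \eqref{frame}, permuting the lines of $z$ within classes changes $q$ by $O(\eta)$. Choose $\eta$ so that this is at most $\ep/2$. Let $\zeta_0$ be the centred Gaussian matrix with the same second moments as a uniformly permuted copy of $z$. Then $\zeta_0\in\cT$, $\E q(\zeta_0)\ge\ep/2$, $\E q(\zeta_0)^2\le C$, and every entry has variance at most $n^{-2+o(1)}$. So some realization has $q(\zeta_0)\ge\ep/4$ and $\|\zeta_0\|_\infty\le n^{-1+o(1)}$. It satisfies $|\zeta_0|\ge c$, and we take $\zeta=\zeta_0/\|\zeta_0\|_\infty$.
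\end{proof}

\begin{proof}[Proof of the sharp lower bound]
Fix $\alpha\in(0,\frac12)$ and let $T=(1-\alpha)\gamma^{-1}\log n$, so that $ne^{-\gamma T}=n^\alpha$. Let $t_1=\kappa\log n<T$, where the small constant $\kappa$ depends only on $\delta$. Put $\beta=\frac12\min(\alpha,c_0\kappa,\frac13)$ and $\theta=n^{-\beta}$. Take $\zeta$ from Lemma \ref{spread}, with a constant $\ep\le\beta\gamma/2$.

Let $W_t$ solve $W'=F(W)$ with $W_0=P+\theta\zeta$. By \eqref{F1}, it stays in $\cP$. Set $\psi=e^{-(T-t_1)A}\zeta/|\zeta|_*$, so that $|\psi|_*\le e^{-\gamma(T-t_1)}$. Lemma \ref{stab} and Jensen's inequality give
\begin{equation}\label{signal}
\ip\psi{W_{t_1}-P}_*=\theta\,\frac{\ip\zeta{e^{-TA}\zeta}_*}{|\zeta|_*}+O(n^{\alpha-2\beta})\ge n^{\alpha-3\beta/2-o(1)}.
\end{equation}

We now round $W_0$ to a table $x$. Let $\xi_t$ solve $\xi'=-\lambda(W_t)\odot\xi$ with $\xi_0=x-W_0$. Each entry of $\xi_t$ is the corresponding entry of $\xi_0$ times a factor in $[0,1]$ that does not depend on $x$. By \eqref{barv}, \eqref{net} and Hoeffding's inequality under $\nu_{W_0}$, there is $x\in\Omega$ with
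$$\|\xi_0\|\le C\sqrt{n\log n},\qquad|\ip\psi{\xi_{t_1}}_*|\le C\sqrt{n\log n}\,|\psi|_*.$$
The matrix $\lambda(W_t)$ is a sum of four rank-one matrices with bounded entries, so $\|\xi_t\|\le e^{Ct}\|\xi_0\|$. Formula \eqref{F2} gives
$$|F(W_t+\xi_t)-F(W_t)+\lambda(W_t)\odot\xi_t|\le C\|\xi_t\|.$$
Also, $F$ is Lipschitz in the Frobenius norm on matrices with bounded entries. For the walk started at $x$, Lemma \ref{mean} and Gronwall's lemma therefore give $|Z_t-W_t-\xi_t|\le Ce^{Ct}\sqrt{n\log n}$. If $\kappa$ is small enough, it follows that $|\ip\psi{Z_{t_1}-W_{t_1}}_*|\le n^{2/3}e^{-\gamma T}$. Combining this with \eqref{late} and \eqref{signal},
$$|y_T|_*\ge\ip\psi{y_{t_1}}_*-O(n^{\alpha-2\beta})\ge n^{\alpha-3\beta/2-o(1)}\longrightarrow\infty.$$
Thus $\tilde d_x(T)\to1$. Since $\alpha$ is arbitrary, (b) follows.
\end{proof}

\subsection{Proof of the upper bound}
Let $|f|\le1$. The second assertion of Proposition \ref{grad} and \eqref{var} give $\Gamma(H_1f)\le e^{16}$. By \eqref{gr}, the function $\phi=H_{T+1}f$ satisfies
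$$\|\Gamma(\phi)\|_\infty\le Ce^{-2(\gamma-\ep)T}+\ngl.$$
To turn this into a bound on $\phi(x)-\pi(f)$, we move from $x$ to $\pi$ along the walk itself. Let
$$I(t)=-\frac d{dt}\pi(h_t\log h_t)=\frac1{2N}\sum_s\pi(\nabla_sh_t\,\nabla_s\log h_t).$$
Then $\int_0^\infty I\le\log|\Omega|\le N$. Using $(a-b)^2\le\frac12(a+b)(a-b)\log(a/b)$ and Cauchy--Schwarz,
$$|\mu_t(\cL\phi)|=\Big|\frac1{2N}\sum_s\pi(\nabla_sh_t\,\nabla_s\phi)\Big|\le\sqrt{I(t)\,\|\Gamma(\phi)\|_\infty}.$$
Integrate over $[0,\log^2n]$ and use Corollary \ref{cor}. We obtain
$$|\phi(x)-\pi(f)|\le\sqrt N\,\log n\,\|\Gamma(\phi)\|_\infty^{1/2}+\ngl.$$
Hence $\tilde d_x(T+1)\le Cn(\log n)e^{-(\gamma-\ep)T}+\ngl$ for every $x$. This tends to zero at $T=(\gamma-2\ep)^{-1}\log n$, which proves (a).\qed

\subsection{Proof of the window bound}
Pedrotti and Salez \cite{PS} proved that a local Poincar\'e inequality bounds the window. Because \eqref{lp} has an additive error, we give a direct argument. Put $f_t=1/(1+h_t)$ and $a(t)=\mu_t(f_t)=1-\pi(f_t)$. The inequality $\min(h,1)\le2h/(1+h)$ and Cauchy--Schwarz give
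\begin{equation}\label{ad}
2a\ge1-\tilde d_x,\qquad1-2a=\tfrac12\,\pi\Big(\frac{(1-h_t)^2}{1+h_t}\Big)\ge\tilde d_x^{\,2}.
\end{equation}
Differentiating,
$$a'=\frac1{2N}\sum_s\pi\big((2+h_t+h_t\circ\tau_s)(\nabla_sf_t)^2\big)=\pi(\Gamma(f_t))+\mu_t(\Gamma(f_t)).$$
The measure $\min(\mu_t,\pi)$ has mass at least $a$. Integrating $(1-2a)^2\le2(f_t-a)^2+2(f_t-1+a)^2$ against it gives
$$a(1-2a)^2\le2\Var_{\mu_t}f_t+2\Var_\pi f_t.$$
By Corollary \ref{cor}, $a'\ge ca(1-2a)^2-\ngl$ for $t\le\log^2n$.

By (a), the first time at which $\tilde d_x\le1-\ep$ is $O(\log n)$. From then on $a\ge\ep/2$, by \eqref{ad}. For any fixed $\ep'>0$, we therefore have $1-2a\le\ep'^2$ after a further time $C/(\ep\ep'^4)$. By \eqref{ad} again, $\tilde d_x\le\ep'$ at that time. This proves (c).\qed

\subsection{Proof of the formula for the relaxation time}
By Corollary \ref{cor}, it remains to show that the gap of $\cL$ is at most $\gamma+o(1)$. Take $z\in\cT$ with $Az=\gamma z$ and $|z|=1$. Put $\phi=z/V$, $f(X)=\ip\phi X$ and $\psi=\cL f+\gamma f$. Since $\ip\phi{Ay}=\gamma\ip\phi y$ for all $y$,
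$$\nabla_s\psi=\ip\phi{(J(X)+A)\Delta_s+R(X,\Delta_s)}.$$
On $\eta$-regular tables we have $J(X)+A=U+O(\eta)$, as in Lemma \ref{metric}. By \eqref{frame} and \eqref{Rs}, on these tables
$$\Gamma(\psi)\le C\eta^2+\frac Cn+\frac Cn\sum_{\text{lines }L}\Big(\sum_{e\in L}\phi_e(X-P)_e\Big)^2.$$
By \eqref{linvar} and \eqref{pimean}, the sum over lines has $\pi$-mean $O(1)$. Letting $t\to\infty$ in Lemma \ref{reg} shows that a uniform table is $\eta$-regular w.o.p., for every fixed $\eta$. Thus $\Var_\pi\psi\le C\pi(\Gamma(\psi))=o(1)$.

Lemma \ref{ell} gives $\pi(\Gamma(f))\ge c|\Pi\phi|^2\ge c$. On the other hand,
$$\tfrac12\pi(\Gamma(f))=\gamma\Var_\pi f-\operatorname{Cov}_\pi(f,\psi).$$
So $\Var_\pi f\ge c$, and the Rayleigh quotient of $f$ is $\gamma+o(1)$. The gap of $K$ is $4/((m-1)(n-1))$ times the gap of $\cL$, which proves (d).\qed

\begin{thebibliography}{99}
\bibitem{BE} D. Bakry and M. \'Emery. Diffusions hypercontractives. \emph{S\'eminaire de Probabilit\'es XIX}, 1985.
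\bibitem{Bar} A. Barvinok. On the number of matrices and a random matrix with prescribed row and column sums and 0--1 entries. \emph{Adv. Math.} 224, 2010. arXiv:0806.1480.
\bibitem{BH} A. Barvinok and J. A. Hartigan. The number of graphs and a random graph with a given degree sequence. \emph{Random Structures Algorithms} 42, 2013.
\bibitem{CF} D. Chafa\"i and M. Fathi. On cutoff via rigidity for high dimensional curved diffusions. arXiv:2412.15969.
\bibitem{CDS} S. Chatterjee, P. Diaconis and A. Sly. Random graphs with a given degree sequence. \emph{Ann. Appl. Probab.} 21, 2011.
\bibitem{CSC} G.-Y. Chen and L. Saloff-Coste. Comparison of cutoffs between lazy walks and Markovian semigroups. arXiv:1304.4587.
\bibitem{DG} P. Diaconis and A. Gangolli. Rectangular arrays with fixed margins. In \emph{Discrete Probability and Algorithms}, Springer, 1995.
\bibitem{EGM} P. L. Erd\H os, C. Greenhill, T. R. Mezei, I. Mikl\'os, D. Solt\'esz and L. Soukup. The mixing time of switch Markov chains: a unified approach. \emph{European J. Combin.} 99, 2022.
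\bibitem{FH} Z. Fang and A. Heeszel. Cutoff for contingency table and torus random walks with low incremental correlations. arXiv:2407.16203.
\bibitem{FQW} W. Fu, Q. Qin and G. Wang. Spectral gap for the binary fixed-margin swap chain. arXiv:2606.22636.
\bibitem{GMT} S. Goel, R. Montenegro and P. Tetali. Mixing time bounds via the spectral profile. \emph{Electron. J. Probab.} 11, 2006.
\bibitem{Gro} M. Gromov. Singularities, expanders and topology of maps, Part 2. \emph{Geom. Funct. Anal.} 20, 2010.
\bibitem{KTV} R. Kannan, P. Tetali and S. Vempala. Simple Markov-chain algorithms for generating bipartite graphs and tournaments. \emph{Random Structures Algorithms} 14, 1999.
\bibitem{Mac} \emph{Macroscopic cutoff for a constrained switch chain.} Preprint, arXiv:2612.19353.
\bibitem{NN} E. Nestoridi and O. Nguyen. On the mixing time of the Diaconis--Gangolli random walk on contingency tables over $\mathbb Z/q\mathbb Z$. arXiv:1808.06157.
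\bibitem{OAI} OpenAI. Polynomial mixing of the switch chain for every graphical degree sequence. Preprint, September 2026.
\bibitem{PS} F. Pedrotti and J. Salez. The local product condition implies cutoff. arXiv:2607.05345.
\bibitem{Rob} S. J. Robertson. Mixing times of switch chains via high-dimensional expansion. arXiv:2610.09506.
\bibitem{Sal} J. Salez. Cutoff for non-negatively curved Markov chains. arXiv:2102.05597.
\bibitem{TY1} K. Tikhomirov and P. Youssef. Sharp Poincar\'e and log-Sobolev inequalities for the switch chain on regular bipartite graphs. arXiv:2007.02729.
\bibitem{TY2} K. Tikhomirov and P. Youssef. Regularized modified log-Sobolev inequalities, and comparison of Markov chains. arXiv:2206.12477.
\end{thebibliography}
\end{document}
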